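\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Np}{N^{1,p}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Xb}{\overline{X}}

\begin{document}

\title{Ancona inequalities, the boundary Harnack principle at infinity and Martin kernels for $p$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract}.
On a Gromov hyperbolic metric measure space with bounded geometry and a spectral gap, we prove Ancona's inequalities and the boundary Harnack principle at infinity for $p$-harmonic functions, for every $1<p<\infty$. This includes pinched Cartan--Hadamard manifolds and nonelementary hyperbolic groups. Consequently, each point of the Gromov boundary carries a $p$-harmonic Martin kernel, which is unique up to a bounded factor.

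On manifolds and graphs with a cocompact group action, the kernel at each Myrberg point is unique up to a constant. In contrast, for every $p\ne2$ we construct a hyperbolic graph on which uniqueness fails. Thus Ancona's identification of the Martin boundary with the Gromov boundary holds for all nonamenable hyperbolic weighted graphs of bounded geometry if and only if $p=2$.
}

\medskip

\noindent{\small \emph{Key words and phrases}:
Ancona inequality, boundary Harnack principle, Cartan--Hadamard manifold, Floyd metric, Green function, Gromov hyperbolic space, Martin boundary, metric space, $p$-harmonic function.}

\section{Introduction}

Our subject is the behaviour at infinity of positive $p$-harmonic functions, $1<p<\infty$, on negatively curved manifolds, graphs and metric spaces. We ask how much of the linear theory of Anderson--Schoen and Ancona survives when $p\ne2$. The Ancona inequalities and the boundary Harnack principle turn out to hold for every $p$, whereas the identification of the Martin boundary can fail.

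For $p=2$ the picture is classical. Let $X$ be a Cartan--Hadamard manifold with curvature between two negative constants, or a nonamenable Gromov hyperbolic graph of bounded degree. Then the Green function is multiplicative along geodesics, up to constants. Positive harmonic functions which vanish on a part of the boundary at infinity decay there at the same rate. Finally, the Martin boundary coincides with the Gromov boundary $\partial X$. These results are due to Anderson--Schoen~\cite{AS} and Ancona~\cite{An87},~\cite{An88}. Their proofs rely on superposition, which is lost for the equation
\[
\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0 .
\]

Without superposition there is no integral representation, and the Martin boundary problem is posed as a uniqueness question, as in Lewis--Nystr\"om~\cite{LN}. A \emph{Martin kernel} at $\xi\in\partial X$ is a positive $p$-harmonic function on $X$ which tends to $0$ at every point of $\partial X\setminus\{\xi\}$. We denote the set of such functions by $\K_\xi$. The question is whether $\K_\xi$ consists of the multiples of a single function.

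\medskip

\emph{Everywhere below, $1<p<\infty$ and $X=(X,d,\mu)$ is a proper geodesic space with bounded geometry and a spectral gap, in the sense of \textup{(A1)} and \textup{(A2)} in Section~\ref{s-prel}. In this introduction, $X$ is also Gromov $\delta$-hyperbolic.}

\medskip

Let $G(\cdot,y)$ be the $p$-capacitary potential of the ball $B(y,1)$ in $X$. It plays the role of the Green function with pole at $y$, see Remark~\ref{r-green}. Write
\[
(x|z)_o=\tfrac12\bigl(d(x,o)+d(z,o)-d(x,z)\bigr)
\quad\text{and}\quad
S_t(z,o)=\{x\in X:(x|z)_o<t\}.
\]
Thus $S_t(z,o)$ is the shadow cast by a ball around $o$, with the light at $z$. A function \emph{vanishes at infinity in} $E\subset X$ if it tends to $0$ along every sequence in $E$ which leaves all bounded sets.

\begin{thm}\label{t-main}
Let $t>0$ and $T=t+\delta+2$. There is a constant $C$, depending only on $t$, $p$, $\delta$ and the constants in \textup{(A1)} and \textup{(A2)}, with the following properties.
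\begin{enumerate}
\item\label{m-a} \textup{(Ancona inequalities)} If $(x|z)_y\le t$, in particular if $y$ lies on a geodesic from $x$ to $z$, then
\[
C^{-1}G(x,y)G(y,z)\le G(x,z)\le C\,G(x,y)G(y,z).
\]
\item\label{m-b} \textup{(Boundary Harnack principle)} If $u$ and $v$ are positive and $p$-harmonic in $S_T(z,o)$, and $v$ vanishes at infinity in $S_T(z,o)$, then
\[
\frac{v(x)}{v(o)}\le C\,\frac{u(x)}{u(o)}\quad\text{for all }x\in S_t(z,o).
\]
\end{enumerate}
\end{thm}

This identifies $\partial X$ with the set of Martin kernels modulo comparability.

\begin{thm}\label{t-kernel}
Let $\xi\in\partial X$ and $o\in X$.
\begin{enumerate}
\item\label{k-a} If $y_j\to\xi$, then a subsequence of $G(\cdot,y_j)/G(o,y_j)$ converges locally uniformly to an element of $\K_\xi$.
\item\label{k-b} If $u,v\in\K_\xi$, then $\sup_X v/u\le C\inf_X v/u$, with $C$ independent of $\xi$, $u$ and~$v$.
\item\label{k-c} If $u\in\K_\xi$ and $v\in\K_{\xi'}$ with $\xi'\ne\xi$, then $u/v$ is unbounded.
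\end{enumerate}
\end{thm}

When $X$ has many symmetries, the factor $C$ can be removed at typical points. Let $\Gamma$ be a group of isometries of $X$. Then $\xi\in\partial X$ is a \emph{Myrberg point} if for all distinct $a,b\in\partial X$ there are $\gamma_j\in\Gamma$ with $\gamma_j\xi\to a$ and $\gamma_jo\to b$.

\begin{thm}\label{t-myr}
Let $X$ be a Riemannian manifold or a weighted graph, and let $\Gamma$ be a group of measure-preserving isometries acting cocompactly on $X$. If $\xi$ is a Myrberg point, then all functions in $\K_\xi$ are proportional. In particular, $G(\cdot,y)/G(o,y)$ converges as $y\to\xi$.
\end{thm}

For nonelementary hyperbolic groups, and for universal covers of closed negatively curved manifolds, the Myrberg points form a dense $G_\delta$ set. In the latter case they include the endpoint of almost every geodesic ray. In a rank one symmetric space, every boundary point is a Myrberg point. See Remark~\ref{r-myr}.

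In general, however, Theorem~\ref{t-kernel}\,\ref{k-b} cannot be improved to proportionality.

\begin{thm}\label{t-ex}
For every $p\ne2$ there is a nonamenable Gromov hyperbolic graph $X$ of bounded degree, with conductances between two positive constants, and a point $\xi\in\partial X$ such that $\K_\xi$ contains two nonproportional functions.
\end{thm}

By Ancona~\cite{An88}, no such graph exists for $p=2$. The Martin boundary problem in Ancona's class of graphs is therefore decided for every $p$. We do not decide whether uniqueness holds at \emph{every} boundary point in the smaller classes of hyperbolic groups and pinched Cartan--Hadamard manifolds.

For $p\neq 2$, the Dirichlet problem at infinity was solved by Holopainen~\cite{Ho} on pinched Cartan--Hadamard manifolds, and by Holopainen--Lang--V\"ah\"akangas~\cite{HLV} on Gromov hyperbolic metric measure spaces, under assumptions similar to ours. Martin kernels for the $p$-Laplacian on real hyperbolic space are considered in Dutta--Sandeep~\cite{DS}. We know of no earlier version of Theorems~\ref{t-main} and~\ref{t-kernel} for $p\neq 2$ in variable curvature or on hyperbolic groups.

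More is known for Euclidean domains. Lewis--Nystr\"om~\cite{LN} studied the boundary Harnack principle and the Martin boundary problem in Lipschitz domains. Their method is based on linearization and needs a nonvanishing gradient. The work closest to ours is the recent preprint by Hara~\cite{Hara}, who proves the boundary Harnack principle in all uniform domains in $\mathbf{R}^n$, also with admissible weights. He also gives a weighted homogeneous monotone operator for which a quotient of solutions has no boundary limit.

Lemma~\ref{l-cacc} below shares with~\cite{Hara} the idea of testing both equations with functions of the quotient, so that both gradients are controlled. Hara then uses a De Giorgi iteration, which depends on a doubling ambient measure and on the smallness of boundary layers. These are not available here, even after uniformizing $X$ as in Bonk--Heinonen--Koskela~\cite{BHK}. Indeed, the measure $e^{-p\eps d(\cdot,o)}\,d\mu$, which preserves the $p$-energy, typically has infinite mass near every boundary point.

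We use instead the spectral gap together with very high powers of the quotient. This gives Theorem~\ref{t-loc}, which requires no hyperbolicity. Its final step, a repeated halving of the distance with summable errors, resembles the proofs of linear Ancona inequalities in Gou\"ezel~\cite{Gou} and Gekhtman--Gerasimov--Potyagailo--Yang~\cite{GGPY}.

Section~\ref{s-prel} collects the background material. The general estimate for quotients is proved in Section~\ref{s-quot} and applied to Theorems~\ref{t-main} and~\ref{t-kernel} in Section~\ref{s-anc}. In Section~\ref{s-myr} we find the critical integrability exponent of $G$ at infinity and use it to prove Theorem~\ref{t-myr}. The graphs in Theorem~\ref{t-ex} are constructed in Section~\ref{s-ex}.

\section{Preliminaries}\label{s-prel}

We denote by $\Np(X)$ the Newtonian Sobolev space and by $g_f$ the minimal $p$-weak upper gradient of $f$, see Bj\"orn--Bj\"orn~\cite{BB}. Our standing assumptions on the proper geodesic space $X$ and the complete Borel measure $\mu$ are the following.

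\begin{itemize}
\item[(A1)] $\mu(B(x,1))\simeq1$ for all $x\in X$. For each $R>0$, the measure $\mu$ is doubling and supports a $p$-Poincar\'e inequality for all balls of radius at most $R$, with constants depending only on $R$.
\item[(A2)] $\int_X|f|^p\,d\mu\le C\int_Xg_f^p\,d\mu$ for all $f\in\Np(X)$.
\end{itemize}

Here $A\lesssim B$ means $A\le CB$, and $A\simeq B$ means $A\lesssim B\lesssim A$. Unless we say otherwise, the positive constants $C$ and $c$ depend only on $p$, on the constants in (A1) and (A2), and on $\delta$ when $X$ is hyperbolic.

The assumptions hold on complete Riemannian manifolds with Ricci curvature bounded from below, volumes of unit balls bounded from below and positive Cheeger constant. Pinched Cartan--Hadamard manifolds are of this type. They also hold on nonamenable graphs of bounded degree with conductances $c_{xy}\simeq1$. We regard such a \emph{weighted graph} as a metric graph with edges of unit length and $d\mu=c_{xy}\,ds$ on the edge $xy$.

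A continuous function $u\in\Np_{\rm loc}(\Om)$ is \emph{$p$-harmonic} in an open set $\Om$ if
\[
\int_{\{\varphi\ne0\}}g_u^p\,d\mu\le\int_{\{\varphi\ne0\}}g_{u+\varphi}^p\,d\mu
\]
for all $\varphi\in\Np(X)$ with compact support in $\Om$. For \emph{superminimizers} this is required only when $\varphi\ge0$. Put $\Phi(s)=|s|^{p-2}s$, for numbers and for vectors. On a manifold, $p$-harmonicity means that $\operatorname{div}\Phi(\nabla u)=0$ weakly. On a weighted graph, an entire $p$-harmonic function is one that is affine on edges and satisfies $\sum_{y\sim x}c_{xy}\Phi(u(y)-u(x))=0$ at each vertex $x$.

By (A1) and a covering argument,
\begin{equation}\label{e-vol}
\mu(B(x,R))\le e^{CR}\ \text{ for }R\ge1,\qquad \mu(B(x,r))\ge cr^{C}\ \text{ for }r\le1 .
\end{equation}
The following facts are proved in Kinnunen--Shanmugalingam~\cite{KS} and \cite[Chapters~7--9]{BB}; for local assumptions see~\cite{BBloc}. Locally uniform limits of $p$-harmonic functions are $p$-harmonic. Nonnegative superminimizers satisfy the weak Harnack inequality. Lower semicontinuously regularized superminimizers obey the comparison principle with $p$-harmonic functions. Moreover, there is $\alpha\in(0,1]$ such that each positive $p$-harmonic function $u$ in $B(x,1)$ satisfies
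\begin{equation}\label{e-hol}
|\log u(y)-\log u(x)|\le Cd(x,y)^\alpha\quad\text{for }y\in B(x,\tfrac12),
\end{equation}
and $\int_{B(x,1/2)}g_{\log u}^p\,d\mu\le C$.

Let $E'$ denote the open $1$-neighbourhood of a set $E$, and let $u$ be positive and $p$-harmonic in $E'$. If $E$ is a geodesic from $x$ to $y$, then iterating \eqref{e-hol} gives
\begin{equation}\label{e-chain}
|\log u(x)-\log u(y)|\le C(1+d(x,y)).
\end{equation}
If $E$ is any Borel set and $\omega>0$ satisfies $\omega(x)\simeq\omega(y)$ for $d(x,y)\le1$, then covering $E$ by balls of radius $\frac12$ gives
\begin{equation}\label{e-grad}
\int_E\omega\, g_{\log u}^q\,d\mu\lesssim\int_{E'}\omega\,d\mu,\quad 0<q\le p .
\end{equation}

Let $G(\cdot,y)$ be the lower semicontinuously regularized minimizer of $\int_Xg_f^p\,d\mu$ among all $f\in\Np(X)$ with $f=1$ on $B(y,1)$. It exists by (A2) and the direct method, as for the obstacle problem in \cite[Chapter~7]{BB}. It is a superminimizer in $X$ with values in $(0,1]$, and it is $p$-harmonic outside $\overline{B(y,1)}$.

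\begin{lem}\label{l-G}
For each $y$, the function $G(\cdot,y)$ vanishes at infinity in $X$. Moreover, for all $x,x',y,z\in X$,
\begin{gather}
|\log G(x,y)-\log G(x',y)|\le C(1+d(x,x')),\label{e-G1}\\
G(x,z)\gtrsim G(x,y)G(y,z).\label{e-G2}
\end{gather}
In particular, $G(x,y)\ge e^{-C(1+d(x,y))}$.
\end{lem}

\begin{proof}
The weak Harnack inequality gives $G(\cdot,y)\simeq1$ on $B(y,4)$. Together with \eqref{e-hol} outside $B(y,3)$, this proves \eqref{e-G1}. Since $G(\cdot,y)\in L^p(X)$ and unit balls have measure $\simeq1$, it follows from \eqref{e-G1} that $G(\cdot,y)$ vanishes at infinity.

By \eqref{e-G1}, inequality \eqref{e-G2} holds for $x\in\overline{B(y,2)}$. For other $x$, compare $G(\cdot,z)$ with $cG(y,z)G(\cdot,y)-s$ in $B(y,R)\setminus\overline{B(y,2)}$, where $s>0$ and $R$ is large, and let $s\to0$.
\end{proof}

\begin{remark}\label{r-green}
Let $u>0$ be $p$-harmonic in $X\setminus\{y\}$, vanish at infinity and satisfy $u\simeq1$ on $\{x:d(x,y)=2\}$. Then $u\simeq G(\cdot,y)$ outside $B(y,2)$, by the comparison principle. Hence, for well separated points, $G$ can be replaced in Theorem~\ref{t-main} by the Green functions normalized in this way.
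\end{remark}

For $\eps>0$ and $o\in X$, the \emph{Floyd metric} is
\[
d_o(x,y)=\inf_\sigma\int_\sigma e^{-\eps d(\cdot,o)}\,ds,
\]
where the infimum is over all rectifiable curves from $x$ to $y$. If $\zeta$ is $L$-Lipschitz with respect to $d_o$, then $g_\zeta\le Le^{-\eps d(\cdot,o)}$ a.e.

The space $X$ is \emph{$\delta$-hyperbolic} if
\begin{equation}\label{e-hyp}
(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta\quad\text{for all }x,y,z,o\in X .
\end{equation}
Then $\Xb=X\cup\partial X$ is compact and metrizable. If $x_j\to\xi\in\partial X$, then $y_j\to\xi$ if and only if $(x_j|y_j)_o\to\infty$. By \cite[Lemma~4.10]{BHK} there is $\eps=\eps(\delta)>0$ such that
\begin{equation}\label{e-floyd}
d_o(x,y)\gtrsim e^{-\eps(x|y)_o}\quad\text{whenever }d(x,y)\ge1 .
\end{equation}
In hyperbolic spaces we always use this $\eps$. If $\sigma$ is a geodesic ray from $o$ to $\xi$ and $m>0$, then \eqref{e-hyp} shows that
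\begin{equation}\label{e-ray}
(x|\sigma(m))_o\ge m-\delta\quad\text{for all $x\in X$ near }\xi .
\end{equation}
By compactness, each $u\in\K_\xi$ vanishes at infinity in every set whose closure in $\Xb$ omits $\xi$.

\section{A general estimate for quotients}\label{s-quot}

\emph{Hyperbolicity is not assumed in this section. We fix $o\in X$ and $\eps>0$, and write $|x|=d(x,o)$.}

\medskip

The following theorem says that a quotient of $p$-harmonic functions is almost maximized at a bounded distance from $o$.

\begin{thm}\label{t-loc}
Let $L\ge1$, let $\zeta\colon X\to[0,1]$ be $L$-Lipschitz with respect to $d_o$, and put $\Om=\{\zeta>0\}$. Let $u$ and $v$ be positive $p$-harmonic functions in $\Om$ such that $v$ vanishes at infinity in $\Om$ and
\begin{equation}\label{e-growth}
|\log u(x)|+|\log v(x)|\le L(1+|x|),\quad x\in\Om .
\end{equation}
Then there are $R_0$ and $C$, depending only on $\eps$, $L$, $p$ and the constants in \textup{(A1)} and \textup{(A2)}, such that
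\[
\sup_{\{\zeta=1\}}\log\frac vu\le\sup_{\Om\cap B(o,R)}\log\frac vu+Ce^{-\eps R/50}\quad\text{for all }R\ge R_0 .
\]
In particular, $v\le Cu$ on $\{\zeta=1\}$.
\end{thm}

The equation enters mainly through the next Caccioppoli inequality. The important point is that its constant grows only polynomially in $\beta$.

\begin{lem}\label{l-cacc}
Let $u$ and $v$ be positive and $p$-harmonic in an open set $\Om$. Let $\beta\ge1$, $t>0$, $v_t=(v-t)_+$ and $h_t=v_t^{1+\beta}u^{-\beta}$. Then
\[
\|g_{h_t\eta}\|_{L^p}\le C(p)\beta^2\|h_tg_\eta\|_{L^p}
\]
for every Lipschitz function $\eta\ge0$ with compact support in $\Om$.
\end{lem}

We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem~\ref{t-loc}]
In this proof the constants may depend on $\eps$ and $L$, and $R_0$ is taken large in terms of them. Put $w=\log(v/u)$.

\emph{Claim.} Let $\zeta(x)\ge\frac12$, $r:=|x|\ge R_0$ and $\beta=e^{\eps r/40}$. Then there is $y\in\Om$ with
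\begin{equation}\label{e-claim}
|y|<\frac r2,\qquad \zeta(y)>\zeta(x)-\frac2\beta\qquad\text{and}\qquad w(x)\le w(y)+\frac{Cr}\beta .
\end{equation}

To prove this, let $k=\beta^2$ and
\[
\chi=\min\bigl\{1,\bigl(\beta(\zeta-\zeta(x))+2\bigr)_+\bigr\}.
\]
The support of $\chi$ lies in $\{\zeta\ge\frac14\}\subset\Om$, and $g_\chi\le\beta Le^{-\eps|\cdot|}$. Since $\{v>t\}$ is bounded, Lemma~\ref{l-cacc} applies to $\eta=\chi^k$, after multiplying $\eta$ by a cut-off function which equals $1$ on a large ball. Together with (A2) it gives
\[
\int h_t^p\chi^{kp}\,d\mu\le\int h_t^p\chi^{(k-1)p}\theta^p\,d\mu,
\quad\text{where }\theta(y)=C\beta^5e^{-\eps|y|}.
\]
The left-hand side is finite. The part of the right-hand side where $\chi\ge2\theta$ is at most $2^{-p}$ times the left-hand side and can be absorbed. Letting $t\to0$, we get by monotone convergence that
\begin{equation}\label{e-key}
\int h^p\chi^{kp}\,d\mu\le2\int_{\{0<\chi<2\theta\}}h^p\chi^{(k-1)p}\theta^p\,d\mu,
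\quad\text{where }h=ve^{\beta w}.
\end{equation}

Let $W=\sup\{w(y):\chi(y)>0,\ |y|<r/2\}$, with $\sup\emptyset=-\infty$. By \eqref{e-vol} and \eqref{e-growth}, the points with $|y|<r/2$ contribute at most $e^{Cr+p\beta W}$ to the right-hand side of \eqref{e-key}.

If $|y|\ge r/2$, then $\beta^5\le e^{\eps|y|/4}$, and so $2\theta(y)\le e^{-\eps|y|/2}$. Also $h(y)\le e^{C\beta|y|}$, by \eqref{e-growth}. Using \eqref{e-vol}, we see that these points contribute at most
\[
2\int_{\{|y|\ge r/2\}}\exp\bigl(p(C\beta-\tfrac12\eps\beta^2)|y|\bigr)\,d\mu(y)\le e^{-\beta^2}.
\]

We next bound the left-hand side of \eqref{e-key} from below. On $B(x,1)$ we have $|\zeta-\zeta(x)|\le Le^{-\eps(r-1)}<1/\beta$. Thus $B(x,1)\subset\Om$ and $\chi=1$ there. By \eqref{e-hol}, $w\ge w(x)-C/\beta$ on the ball $B(x,\beta^{-1/\alpha})$. This ball has measure at least $e^{-Cr}$, and $v\ge e^{-Cr}$ on it. Hence \eqref{e-key} yields
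\[
e^{-Cr+p\beta w(x)}\le e^{Cr+p\beta W}+e^{-\beta^2}.
\]
By \eqref{e-growth}, the left-hand side is at least $e^{-C\beta r}\ge2e^{-\beta^2}$, so the last term can be absorbed. It follows that $W>-\infty$ and $w(x)\le W+Cr/\beta$. The claim is proved.

Now let $\zeta(x_0)=1$ and $R\ge R_0$. As long as $|x_j|\ge R$, let $x_{j+1}$ be the point which the claim provides for $x_j$. Since $|x_{j+1}|<|x_j|/2$, the sum of $|x_j|e^{-\eps|x_j|/40}$ over these $j$ is at most $Ce^{-\eps R/50}$. By \eqref{e-claim}, $\zeta(x_j)$ therefore stays above $\frac12$, so the claim remains applicable. The process stops at some $x_J\in\Om\cap B(o,R)$, and $w(x_0)\le w(x_J)+Ce^{-\eps R/50}$. The last assertion follows on taking $R=R_0$ and using \eqref{e-growth}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l-cacc}]
We use the chain rule $g_{F(f_1,f_2,f_3)}\le\sum_i|\partial_iF|\,g_{f_i}$ for $F\in C^1$, which follows by differentiating along $p$-almost every curve. Put $m=p\beta$, $q=v_t/u$ and
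\[
a=\|\eta q^\beta g_v\|_{L^p},\qquad b=\|\eta q^{\beta+1}g_u\|_{L^p},\qquad e=\|h_tg_\eta\|_{L^p}.
\]
These are finite, because $u$, $1/u$ and $v$ are bounded on the support of $\eta$.

Let $\varphi=v_t^{m+1}u^{-m}\eta^p$. For small $s>0$,
\[
g_{v-s\varphi}\le\bigl(1-s(m+1)q^m\eta^p\bigr)g_v+smq^{m+1}\eta^pg_u+spq^mv_t\eta^{p-1}g_\eta .
\]
We insert this into the minimizing property of $v$ and differentiate at $s=0$. The result is
\[
(m+1)a^p\le\int g_v^{p-1}\bigl(mq^{m+1}\eta^pg_u+pq^mv_t\eta^{p-1}g_\eta\bigr)\,d\mu\le a^{p-1}(mb+pe),
\]
by H\"older's inequality. In the same way, comparing $u$ with $u+sv_t^{m+p}u^{1-m-p}\eta^p$ gives
\begin{align*}
(m+p-1)b^p&\le\int g_u^{p-1}q^{m+p-1}\bigl((m+p)\eta^pg_v+pv_t\eta^{p-1}g_\eta\bigr)\,d\mu\\
&\le b^{p-1}\bigl((m+p)a+pe\bigr).
\end{align*}
Thus
\[
(m+1)a\le mb+pe\qquad\text{and}\qquad(m+p-1)b\le(m+p)a+pe .
\]
Since $(m+1)(m+p-1)-m(m+p)=p-1>0$, we conclude that
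\[
\max\{a,b\}\le\frac{p(2m+p+1)}{p-1}\,e .
\]
It remains to note that $\|g_{h_t\eta}\|_{L^p}\le(\beta+1)a+\beta b+e$.
\end{proof}

\section{Ancona inequalities and the boundary Harnack principle}\label{s-anc}

Our first application still needs no hyperbolicity. For random walks on groups, inequalities of this form were proved in~\cite{GGPY}.

\begin{thm}\label{t-floyd}
For all $\eps,\kappa>0$ there is $C=C(\eps,\kappa)$ such that
\[
G(x,z)\le C\,G(x,y)G(y,z)\quad\text{whenever }d_y(x,z)\ge\kappa .
\]
For each $R>0$, the same inequality holds with $C=C(R)$ if $d(y,z)\le R$.
\end{thm}

\begin{proof}
If $d(y,z)\le R$, then $G(y,z)\simeq G(z,y)\simeq1$, and \eqref{e-G2} gives $G(x,z)\lesssim G(x,y)$. This proves the last statement. The case $d(x,y)\le2$ follows from \eqref{e-G1}.

We may thus assume that $d(x,y)>2$, and that $d(y,z)$ is so large that $d_y(\cdot,z)\le\kappa/2$ on $\overline{B(z,1)}$. Put
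\[
\zeta=\min\bigl\{1,\ (2d_y(\cdot,z)/\kappa-1)_+,\ (d(\cdot,y)-1)_+\bigr\}.
\]
This function is Lipschitz with respect to $d_y$, with constant $\max\{2/\kappa,e^{2\eps}\}$. It vanishes on $\overline{B(y,1)}\cup\overline{B(z,1)}$, and $\zeta(x)=1$. By Lemma~\ref{l-G}, we can apply Theorem~\ref{t-loc} with $o=y$, $u=G(\cdot,y)$ and $v=G(\cdot,z)/G(y,z)$. It gives $v(x)\le Cu(x)$.
\end{proof}

\emph{In the rest of this section, $X$ is $\delta$-hyperbolic.}

\begin{lem}\label{l-cut}
Let $t>0$ and $z,o\in X$. There is $\zeta\colon X\to[0,1]$, which is $L$-Lipschitz with respect to $d_o$ for some $L=L(t,\delta)$, such that $\zeta=1$ on $S_t(z,o)$ and $\{\zeta>0\}=S_{t+\delta+1}(z,o)$.
\end{lem}

\begin{proof}
Let $x\in S_t(z,o)$ and $y\in E:=X\setminus S_{t+\delta+1}(z,o)$. As $(\,\cdot\,|z)_o$ is $1$-Lipschitz, we have $d(x,y)\ge1$. By \eqref{e-hyp}, $(x|y)_o<t+\delta$. Hence $d_o(x,y)\ge\kappa$ for some $\kappa=\kappa(t,\delta)>0$, by \eqref{e-floyd}. Take $\zeta=\min\{1,d_o(\cdot,E)/\kappa\}$, or $\zeta\equiv1$ if $E$ is empty.
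\end{proof}

We will need the following quantitative form of Theorem~\ref{t-main}\,\ref{m-b}.

\begin{thm}\label{t-bhp}
Let $u$ and $v$ be as in Theorem~\ref{t-main}\,\ref{m-b}. Then $v/v(o)\le Cu/u(o)$ in $S_t(z,o)$, and
\begin{equation}\label{e-bhp}
\sup_{S_t(z,o)}\log\frac vu\le\sup_{S_T(z,o)\cap B(o,R)}\log\frac vu+Ce^{-\eps R/50},\quad R\ge R_0 .
\end{equation}
Here $C$ and $R_0$ may depend on $t$, but not on $u$, $v$, $z$ or $o$.
\end{thm}

\begin{proof}
We may assume that $u(o)=v(o)=1$. The function $(\,\cdot\,|z)_o$ is $1$-Lipschitz and nondecreasing along geodesics starting at $o$. So if $x\in S_{T-1}(z,o)$, then the $1$-neighbourhood of a geodesic from $o$ to $x$ lies in $S_T(z,o)$. By \eqref{e-chain}, the growth condition \eqref{e-growth} thus holds in $S_{T-1}(z,o)$. Now apply Theorem~\ref{t-loc} with $\zeta$ from Lemma~\ref{l-cut}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
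Part~\ref{m-b} is contained in Theorem~\ref{t-bhp}, and the lower bound in \ref{m-a} is \eqref{e-G2}. The upper bound follows from Theorem~\ref{t-floyd}. Indeed, if $d(x,z)\ge1$ then $d_y(x,z)\gtrsim e^{-\eps t}$ by \eqref{e-floyd}, and otherwise $d(y,z)\le t+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-kernel}]
\ref{k-a} By \eqref{e-hol}, \eqref{e-G1} and Ascoli's theorem, a subsequence converges locally uniformly to a positive $p$-harmonic function $u$ on $X$. Each $\xi'\in\partial X\setminus\{\xi\}$ has a neighbourhood $U$ such that $(x|y_j)_o$ is bounded, uniformly for $x\in U\cap X$ and large $j$. Theorem~\ref{t-main}\,\ref{m-a} then gives $u\le C_UG(\cdot,o)$ in $U\cap X$. Hence $u\in\K_\xi$.

\ref{k-b} Let $x,y\in X$ and let $\sigma$ be a geodesic ray tending to $\xi$. Put $t=\delta+1$, $o'=\sigma(k)$ and $z=\sigma(2k)$, where $k$ is large. We have $(\sigma(0)|z)_{o'}=0$ and $(\sigma(0)|x)_{o'}\ge k-d(x,\sigma(0))>\delta$. Thus \eqref{e-hyp} shows that $x\in S_t(z,o')$, and likewise $y\in S_t(z,o')$. By \eqref{e-ray}, the closure of $S_T(z,o')$ omits $\xi$. Two applications of Theorem~\ref{t-main}\,\ref{m-b} give
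\[
\frac{v(x)}{u(x)}\le C\frac{v(o')}{u(o')}\le C^2\frac{v(y)}{u(y)} .
\]

\ref{k-c} If $u/v$ were bounded, then $u$ would tend to $0$ at every point of $\partial X$. This contradicts the maximum principle.
\end{proof}

\section{Integrability at infinity and Myrberg points}\label{s-myr}

\emph{In this section $X$ is hyperbolic, and $X$ and $\Gamma$ are as in Theorem~\ref{t-myr}. We fix $o\in X$ and write $|x|=d(x,o)$ and $G=G(\cdot,o)$.}

\medskip

On a graph, $\nabla$ denotes the derivative along arbitrarily oriented edges. Thus in both cases $g_f=|\nabla f|$, and minimizers satisfy the weak Euler--Lagrange equation. The exponent $p-1$ is critical for the integrability of $G$, in the following sense.

\begin{lem}\label{l-int}
We have
\begin{equation}\label{e-int}
\int_{B(o,R)}G^{p-1}\,d\mu\lesssim R\quad\text{for }R\ge1 .
\end{equation}
Moreover, there is $b_0\in\partial X$ such that $\int_{U\cap X}G^{p-1}\,d\mu=\infty$ for every neighbourhood $U$ of $b_0$.
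\end{lem}

\begin{proof}
Let $\kappa=\int_X|\nabla G|^p\,d\mu\simeq1$. If $\varphi\in\Np(X)$ equals a constant $s$ on $B(o,1)$, then $\varphi-sG$ is an admissible variation of $G$. Hence
\[
\int_X\Phi(\nabla G)\cdot\nabla\varphi\,d\mu=s\kappa .
\]
Taking $\varphi=\min\{G,s\}$ with $0<s\le1$ and using (A2), we get $\mu(\{G\ge s\})\lesssim s^{1-p}$. Since $G\ge e^{-CR}$ on $B(o,R)$, summation over dyadic values of $s$ gives \eqref{e-int}.

Taking instead $\varphi=\min\{1,(R+1-|\cdot|)_+\}$ with $R\ge3$, and using \eqref{e-grad}, we obtain
\[
\kappa\le\int_{\{R\le|x|\le R+1\}}|\nabla G|^{p-1}\,d\mu\lesssim\int_{\{R-1\le|x|\le R+2\}}G^{p-1}\,d\mu .
\]
Thus $\int_XG^{p-1}\,d\mu=\infty$, and $b_0$ exists because $\Xb$ is compact.
\end{proof}

\begin{lem}\label{l-vis}
There is $s>0$ such that for each $x\in X$, the set $S_s(o,x)$ contains $V\cap X$ for some neighbourhood $V$ of some point in $\partial X$. Moreover, $\partial X$ has at least two points.
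\end{lem}

\begin{proof}
By (A2), $X$ is unbounded. Translating the midpoints of long geodesics into a fixed compact set and passing to a limit, we get a geodesic line. Hence there is $D_0$ such that for each $x$ some geodesic line $\ell$ satisfies $d(x,\ell(0))\le D_0$. Then $(\ell(m)|\ell(-m))_x\le D_0$ for $m>0$. By \eqref{e-hyp}, after possibly reversing $\ell$, we have $(\ell(m)|o)_x\le D_0+\delta$ for arbitrarily large $m$. Using \eqref{e-hyp} again, we find that $(y|o)_x\le D_0+2\delta$ for all $y$ near $\ell(+\infty)$.
\end{proof}

We now fix $a\in\partial X\setminus\{b_0\}$ and a geodesic ray $\sigma$ from $o$ to $a$. Choose $t_0>0$ and a neighbourhood $U$ of $b_0$ such that $(x|\sigma(m))_o<t_0$ for all $x\in U\cap X$ and all $m\ge0$. Put
\[
t=t_0+\delta+1,\qquad T=t+\delta+2,\qquad z=\sigma(T+\delta+2),
\]
and abbreviate $S_r=S_r(z,o)$. Then $U\cap X\subset S_{t_0}$. By \eqref{e-ray}, the closure of $S_T$ omits~$a$.

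Let $\F$ be the family of all positive $p$-harmonic functions $u$ on $X$ which vanish at infinity in $S_T$ and satisfy $u(o)=1$. It contains the normalized Martin kernels at all boundary points near $a$. The function $G(\cdot,z)$ is $p$-harmonic in $S_T$, and it is comparable to $G$ by \eqref{e-G2}. So Theorem~\ref{t-main}\,\ref{m-b} gives
\begin{equation}\label{e-uG}
u\simeq G\quad\text{in }S_t,\quad\text{for all }u\in\F .
\end{equation}
From here on, constants may depend on $t$.

The next lemma uses an identity of Picone type with test functions that are homogeneous of degree zero. A related integrability argument is used at an isolated pole in~\cite{Car}.

\begin{lem}\label{l-flat}
Let $u_1,\dots,u_n\in\F$ and $R>0$. Then there are $x_j\to b_0$ such that
\[
\osc_{B(x_j,R)}\log\frac{u_i}{u_1}\to0\quad\text{as }j\to\infty,\quad i=1,\dots,n .
\]
\end{lem}

\begin{proof}
Fix $i$ and put $P=\nabla\log u_1$, $Q=\nabla\log u_i$, $H=(u_1u_i)^{(p-1)/2}$ and
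\[
D_i=(\Phi(P)-\Phi(Q))\cdot(P-Q)\ge0 .
\]
Let $\varphi$ be Lipschitz with compact support. We test the equation for $u_1$ with $\varphi Hu_1^{1-p}$ and the equation for $u_i$ with $\varphi Hu_i^{1-p}$. Adding the results gives
\[
\frac{p-1}2\int_X\varphi HD_i\,d\mu=\int_XH(\Phi(P)+\Phi(Q))\cdot\nabla\varphi\,d\mu .
\]
Take $\varphi=\zeta\min\{1,(2-|\cdot|/\rho)_+\}$, where $\rho\ge1$ and $\zeta$ comes from Lemma~\ref{l-cut} with parameter $t_0$. Thus $\zeta=1$ on $U\cap X$ and $\zeta=0$ outside $S_t$. By \eqref{e-uG} and \eqref{e-grad}, the right-hand side is at most
\[
C\int_XG^{p-1}e^{-\eps|x|}\,d\mu+\frac C\rho\int_{B(o,2\rho+1)}G^{p-1}\,d\mu .
\]
This is bounded independently of $\rho$, by \eqref{e-int}. Hence $\int_{U\cap X}G^{p-1}D\,d\mu<\infty$, where $D=\sum_iD_i$.

Let $R'=\lambda(R+1)$, where $\lambda$ is the dilation constant in the Poincar\'e inequality for radii up to $R+1$. There is a neighbourhood $U_1$ of $b_0$ such that $B(x,R')\subset U$ for all $x\in U_1\cap X$. Fubini's theorem, \eqref{e-vol} and \eqref{e-G1} show that
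\[
\int_{U_1\cap X}G(x)^{p-1}\biggl(\int_{B(x,R')}D\,d\mu\biggr)\,d\mu(x)<\infty .
\]
By the choice of $b_0$, there are therefore $x_j\to b_0$ with $\int_{B(x_j,R')}D\,d\mu\to0$.

We have $|P-Q|^p\lesssim D_i$ if $p\ge2$, and $|P-Q|^p\lesssim D_i^{p/2}(|P|+|Q|)^{p(2-p)/2}$ if $p<2$. In both cases $\int_{B(x_j,R')}|P-Q|^p\,d\mu\to0$, by H\"older's inequality and \eqref{e-grad}. The Poincar\'e inequality shows that the mean oscillation of $\log(u_i/u_1)$ over $B(x_j,R+1)$ tends to $0$. The conclusion now follows from the uniform continuity \eqref{e-hol} and from \eqref{e-vol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-myr}]
Let $\tau>0$ and let $s$ be as in Lemma~\ref{l-vis}. Choose $R$ so large that \eqref{e-bhp} holds with an error term at most $\tau$, for both of the parameters $t$ and $s$.

By \eqref{e-hol}, \eqref{e-chain} and Ascoli's theorem, there are $u_1,\dots,u_n\in\F$ such that each $u\in\F$ satisfies $|\log(u/u_i)|\le\tau$ on $B(o,R)$ for some $i$. Applying \eqref{e-bhp} in both orders gives
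\begin{equation}\label{e-net}
|\log(u/u_i)|\le2\tau\quad\text{in }S_t .
\end{equation}

Let $x_j$ be given by Lemma~\ref{l-flat}. For $y\in S_{s+\delta+2}(o,x_j)$ we have
\[
(y|x_j)_o=|x_j|-(y|o)_{x_j}>|x_j|-s-\delta-2 .
\]
These shadows thus shrink to $b_0$, and they lie in $U\cap X\subset S_t$ for large $j$. Fix such a $j$, for which also the oscillations in Lemma~\ref{l-flat} are at most $\tau$. Then \eqref{e-bhp}, with base point $x_j$ and in both orders, shows that each $\log(u_i/u_1)$ has oscillation at most $3\tau$ in $S_s(o,x_j)$. Together with \eqref{e-net} and Lemma~\ref{l-vis}, this gives a point $b\in\partial X$ and a neighbourhood $V$ of $b$ such that $V\cap X\subset S_t$ and
\begin{equation}\label{e-osc}
\osc_{V\cap X}\log\frac vu\le14\tau\quad\text{for all }u,v\in\F .
\end{equation}
Note that $b\ne a$.

Now let $u,v\in\K_\xi$ and $x,y\in X$. Choose $\gamma_k\in\Gamma$ with $\gamma_k\xi\to a$ and $\gamma_ko\to b$. For large $k$, the kernels $u\circ\gamma_k^{-1}$ and $v\circ\gamma_k^{-1}$ at $\gamma_k\xi$ are multiples of functions in $\F$, and $\gamma_kx,\gamma_ky\in V$. By \eqref{e-osc}, the values of $\log(v/u)$ at $x$ and $y$ differ by at most $14\tau$. Since $\tau$ was arbitrary, $v/u$ is constant. The last statement follows from Theorem~\ref{t-kernel}\,\ref{k-a}.
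\end{proof}

\begin{remark}\label{r-myr}
Let $\Gamma$ be a nonelementary hyperbolic group acting properly and cocompactly on $X$. Let $A\subset\partial X$ and $V\subset\Xb$ be open sets which meet $\partial X$. The set of all $\xi$ such that $\gamma\xi\in A$ and $\gamma o\in V$ for some $\gamma\in\Gamma$ is open. It is also dense. Indeed, the fixed point pairs of loxodromic elements are dense in $\partial X\times\partial X$, see Gromov~\cite[Section~8.2]{Gr}. So we may take for $\gamma$ a high power of an element with attracting point in $V$ and repelling point in a prescribed open set. By Baire's theorem, the Myrberg points form a dense $G_\delta$ set.

If $X$ covers a closed negatively curved manifold $M$, then the endpoint of any ray which is dense in the unit tangent bundle of $M$ is a Myrberg point. Almost every ray is dense, since the geodesic flow is ergodic.

In a rank one symmetric space of noncompact type, the isometry group is transitive on $\partial X$ and contains the translations along every geodesic. Thus every $\xi$ is a Myrberg point. Hence $\K_\xi$ consists of the multiples of $e^{-hb_\xi/(p-1)}$, where $b_\xi$ is the Busemann function and $h=\Delta b_\xi$ is the volume entropy.
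\end{remark}

\section{Nonuniqueness of Martin kernels}\label{s-ex}

\emph{In this section $p\ne2$, and functions on graphs are specified on the vertices. We write $\mathbf{N}=\{0,1,2,\dots\}$.}

\medskip

An edge on which a solution is constant conducts small perturbations very well if $p<2$, and hardly at all if $p>2$. We use such edges to keep two halves of a graph from communicating at one boundary point.

The underlying graph is a variant of the combinatorial horoballs of Groves--Manning~\cite{GM}. Let $\mathcal T$ be a connected graph of bounded degree with a root $0$, and write $|\omega|=d_{\mathcal T}(\omega,0)$. Let $\pi\colon \mathcal T\to \mathcal T$ be a map with uniformly bounded fibres such that $|\pi\omega|=\lfloor|\omega|/2\rfloor$ and
\begin{equation}\label{e-pi}
d_{\mathcal T}(\pi\omega,\pi\omega')\le1\quad\text{whenever }d_{\mathcal T}(\omega,\omega')\le2 .
\end{equation}
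Gluing two copies of $\mathcal T$ at the root gives a graph $\widehat{\mathcal T}$ with the same properties. Let $Y$ be the graph on $\widehat{\mathcal T}\times\mathbf{N}$ with \emph{horizontal} edges $(\omega,k)\sim(\omega',k)$ for $\omega\sim\omega'$, and \emph{vertical} edges from $x=(\omega,k)$ up to $x^+=(\pi\omega,k+1)$. It has bounded degree and consists of two halves, which meet in the \emph{axis} $\{0\}\times\mathbf{N}$.

\begin{lem}\label{l-Y}
The graph $Y$ is Gromov hyperbolic and has exactly one boundary point.
\end{lem}

\begin{proof}
Let $k(x)$ be the level of $x$. Let $h(x,y)\ge\max\{k(x),k(y)\}$ be the least level at which the upward rays from $x$ and $y$ are equal or adjacent. By \eqref{e-pi},
\begin{equation}\label{e-ultra}
h(x,z)\le\max\{h(x,y),h(y,z)\}+1 .
\end{equation}
A path from $x$ to $y$ with top level $l$ and $j$ horizontal edges has length at least $2l-k(x)-k(y)+j$. Projecting it to level $l$ and using \eqref{e-pi}, we get $h(x,y)\le l+\lceil\log_2\max\{j,1\}\rceil\le l+\frac12(j+1)$. Hence
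\[
\bigl|d(x,y)-2h(x,y)+k(x)+k(y)\bigr|\le1 .
\]
Given four points, suppose that $h(x,z)$ is the least of $h(x,z)$, $h(y,w)$, $h(x,w)$ and $h(y,z)$; the other cases are symmetric. Then \eqref{e-ultra} gives $h(x,y)+h(z,w)\le h(y,z)+h(x,w)+2$. This yields the four-point condition for $d$, which is equivalent to \eqref{e-hyp}. Finally, for fixed $o$,
\[
(x|y)_o\ge\min\{h(x,o),h(y,o)\}-C,
\]
which tends to $\infty$ as $x$ and $y$ leave all bounded sets.
\end{proof}

We shall use weighted graphs $Z\supset Y$ of bounded degree, with conductances between two positive constants, for which there is a retraction $Z\to Y$ that moves vertices by at most $1$ and maps edges to edges or vertices. Such a $Z$ is also hyperbolic with one boundary point. We require that $Z$ consists of two halves $Z_+$ and $Z_-$ which meet in the axis, and that each edge lies in one of them.

For positive functions $v$, $u$, a bounded function $\psi$ and small $\tau\ne0$, put
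\[
\cN v(x)=\sum_{y\sim x}c_{xy}\Phi\biggl(\frac{v(y)}{v(x)}-1\biggr)
\quad\text{and}\quad
E_\tau=\frac{\cN((1+\tau\psi)u)-\cN u}{\tau}.
\]

\begin{lem}\label{l-red}
Assume that there are positive functions $u$ and $\psi$ on $Z$ such that
\begin{enumerate}
\item\label{r-a} $\cN u$ lies between two positive constants on $Y$, and $\cN u=0$ on $Z\setminus Y$\textup{;}
\item\label{r-b} $\psi$ is bounded, $\psi=1$ on the axis, and $\inf_{Z_+}\psi=\inf_{Z_-}\psi=0$\textup{;}
\item\label{r-c} for all sufficiently small $\tau\ne0$, we have $E_\tau\le0$ everywhere off the axis.
\end{enumerate}
Then $Z$ is contained in a graph $X$ as in Theorem~\ref{t-ex}.
\end{lem}

\begin{proof}
Put $V=\cN u$. Note that $\cN v$ is unchanged if $v$ is multiplied by a constant, and that $\cN v(x)\le\cN v'(x)$ if $v\le v'$ at the neighbours of $x$ and $v(x)=v'(x)$. Fix a small $\tau>0$, let $\hat\psi=\min\{\psi,1\}$ and define
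\[
\overline v=\begin{cases}(1+\tau)u&\text{on }Z_+,\\(1+\tau\hat\psi)u&\text{on }Z_-,\end{cases}
\qquad
\underline v=\begin{cases}(1+\tau)(1-\tau\hat\psi)u&\text{on }Z_+,\\(1-\tau^2)u&\text{on }Z_-.\end{cases}
\]
Then $\underline v\le\overline v$. At each vertex, $\overline v$ is touched from above either by $(1+\tau)u$ or, off the axis, by $(1+\tau\psi)u$. So \ref{r-c} gives $\cN\overline v\le V$. Similarly $\cN\underline v\ge V$, by \ref{r-c} for $-\tau$.

Let $v$ be the supremum of all $v'$ with $\underline v\le v'\le\overline v$ and $\cN v'\ge V$. Then $\cN v\ge V$. If $\cN v(x)>V(x)$, then $v(x)<\overline v(x)$ and $v(x)$ could be increased slightly, which is impossible. Hence $\cN v=V=\cN u$. By \ref{r-b}, $\sup_{Z_+}v/u\ge1+\tau$ and $\inf_{Z_-}v/u\le1$. Thus $u$ and $v$ are not proportional.

Let $q=2^{-1/(p-1)}$. At each $x\in Y$ attach an infinite binary tree with root $x$, all of whose edges have conductance $V(x)/(2(1-q)^{p-1})$. Call the resulting graph $X$. Extend $u$ and $v$ by $q^ju(x)$ and $q^jv(x)$ to the $j$th generation of this tree. Since $2q^{p-1}=1$, both extensions are $p$-harmonic on $X$.

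The graph $X$ is hyperbolic. It is nonamenable and satisfies (A2), because the rooted binary tree does, and every vertex of $Z$ is within distance $1$ of a root. Its boundary consists of the boundary point $\xi$ of $Z$ and the ends of the attached trees. A sequence converging to such an end eventually stays in the corresponding tree. Hence $u,v\in\K_\xi$.
\end{proof}

To verify \ref{r-c}, consider an edge $xy$ and put $q=u(y)/u(x)$. Its contribution to $E_\tau(x)$ is
\begin{equation}\label{e-edge}
c_{xy}\,\frac{\Phi(q(1+\tau\Delta)-1)-\Phi(q-1)}{\tau},\quad\text{where }\Delta=\frac{\psi(y)-\psi(x)}{1+\tau\psi(x)} .
\end{equation}
In the first case below, $\psi$ is modelled on the singular solution $(-t/|x|^p)^{1/(2-p)}$ of the parabolic $p$-Laplace equation in high dimensions.

\begin{proof}[Proof of Theorem~\ref{t-ex} for $1<p<2$]
Let $m=p/(2-p)$, fix an integer $D\ge m$, and put
\[
\nu=D-(m+1)(p-1)=D+1-m\ge1 .
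\]
Let $\mathcal T$ be the rooted tree in which a vertex of generation $n$ has $2^D$ children if $n+1$ is a power of $2$, and one child otherwise. Generation $n\ge1$ has $N_n\simeq n^D$ vertices. Let $\pi\omega$ be the ancestor of $\omega$ in generation $\lfloor|\omega|/2\rfloor$. Then $\pi$ has bounded fibres and satisfies \eqref{e-pi}.

Take $Z=Y$, $u(\omega,k)=\Lambda^k$ and $\psi(\omega,k)=\psi_{|\omega|}$, where $\psi_n=(1+n)^{-m}$. Vertical edges get conductance $1$. Horizontal edges between generations $n-1$ and $n$ get conductance
\[
\frac{n^\nu}{N_n(\psi_{n-1}-\psi_n)^{p-1}}\simeq1 .
\]
Condition \ref{r-b} is clear. Since $(\Lambda-1)^{p-1}-C\le\cN u\le(\Lambda-1)^{p-1}$, condition \ref{r-a} holds if we fix $\Lambda$ large.

Let $x=(\omega,k)$ with $n=|\omega|\ge1$. On the vertical edges at $x$ we have $q=\Lambda^{\pm1}\ne1$ and $|\Delta|\lesssim\psi_n$. By \eqref{e-edge}, they contribute at most $C_\Lambda\psi_n$ to $E_\tau(x)$. On the horizontal edges $q=1$, and they contribute exactly
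\[
\frac{|\tau|^{p-2}}{(1+\tau\psi_n)^{p-1}}\,\frac{n^\nu-(n+1)^\nu}{N_n}\le-c|\tau|^{p-2}n^{\nu-1-D}\le-c|\tau|^{p-2}\psi_n .
\]
As $p<2$, condition \ref{r-c} follows, and Lemma~\ref{l-red} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-ex} for $p>2$]
Fix an integer $m\ge(3p-1)/(p-2)$ and let $K=2^{m+2}$. We shall choose $M\ge1$, then $\Lambda\ge4K$, and finally $|\tau|$ small. The constants $C$ and $c$ depend only on $p$ and $m$.

Let $\mathcal T=\{(n,j)\in\mathbf{N}^2:j\le n\}$, with root $(0,0)$. Distinct points are adjacent if both their coordinates differ by at most $1$. The map $\pi(n,j)=(\lfloor n/2\rfloor,\lfloor j/K\rfloor)$ has the required properties. On each half of $Y$, put
\[
u(n,j,k)=\Lambda^k(1+j)\qquad\text{and}\qquad\psi(n,j,k)=\frac{1+Kj}{(1+n)^m}\le K(1+n)^{1-m}.
\]
Then $\psi(x)\simeq\psi(y)$ for neighbours $x,y\in Y$, and
\begin{equation}\label{e-up}
\psi(x^+)\le\tfrac12\psi(x)\quad\text{and}\quad u(x^+)\ge\frac\Lambda Ku(x)\qquad\text{if }j\ge1 .
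\end{equation}
The edges going up from vertices with $j=0$ get conductance $\Lambda^{1-p}$. All other edges of $Y$ get conductance $1$.

We obtain $Z$ by adding a path alongside each diagonal. In each half of $Y$ and for each $r,k\in\mathbf{N}$, let $x_s=(r+s,s,k)$ and $\psi_0=\psi(x_0)=(1+r)^{-m}$. Let $S$ be the least integer with $\psi(x_S)\le\psi_0/4$. We have $\psi(x_1)\ge4\psi_0$ and $\psi_0/4<\psi(x_{S-1})\le KS^{1-m}$. Hence
\begin{equation}\label{e-S}
2\le S\le4K(1+r)^2\qquad\text{and}\qquad\psi(x_s)\ge c\psi_0\quad\text{for }0\le s\le S .
\end{equation}
Add new vertices $y_1,\dots,y_{S-1}$, and put $y_0=x_0$ and $y_S=x_S$. For $1\le s\le S$, join $y_{s-1}$ to $y_s$ by an edge of conductance $M$. For $0<s<S$, join $y_s$ to $x_s$ by an edge of conductance $1$. The map $y_s\mapsto x_s$ gives the required retraction. Each vertex of $Y$ off the axis meets at most one new edge.

Let $f_0$ be the affine function with $f_0(0)=\psi_0$ and $f_0(S)=(1+S)\psi(x_S)$. Its slope lies in $[-\psi_0,\psi_0/4]$. Define
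\[
f(s)=f_0(s)+\frac{\psi_0s(S-s)}{4S},\qquad u(y_s)=\Lambda^k(1+s),\qquad\psi(y_s)=\frac{f(s)}{1+s}.
\]
This agrees with the earlier definitions at $y_0$ and $y_S$. Since $0<f(s)\le(1+s/2)\psi_0$, we have
\begin{equation}\label{e-cor}
0<\psi(y_s)\le\tfrac34\psi_0\quad\text{for }1\le s\le S .
\end{equation}
In particular, \ref{r-b} holds. The first differences of $f$ are at most $2\psi_0$ in modulus, and its second differences equal $-\psi_0/(2S)$.

It remains to check \ref{r-a} and \ref{r-c}. Clearly $\cN u$ is bounded. Call an edge of $Y$ at $x=(n,j,k)$ \emph{ordinary}, unless it is the edge $xx^+$ and $j\ge1$. On an ordinary edge, either $q\le2$ and $c_{xy}\le1$, or $q=\Lambda$ and $c_{xy}=\Lambda^{1-p}$. Since $\Phi\in C^1$, the ordinary edges contribute at most $C$ in modulus to $\cN u(x)$, and at most $C\psi(x)$ to $E_\tau(x)$, by \eqref{e-edge}. There are three types of vertices.

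\emph{Vertices $x\in Y$ with $j=0$.} The edge $y_0y_1$ starting at $x$ has $q=2$, and $\Delta\le-\psi(x)/5$ by \eqref{e-cor}. Hence
\[
\cN u(x)\ge M-C\qquad\text{and}\qquad E_\tau(x)\le(C-cM)\psi(x).
\]
We fix $M$ so large that $\cN u(x)\ge1$ and $E_\tau(x)\le0$.

\emph{Vertices $x\in Y$ with $j\ge1$.} By \eqref{e-up}, the edge $xx^+$ has $q\ge\Lambda/K$ and $\Delta\le-\psi(x)/3$. A new edge at $x$ has $q\le1$, and $|\Delta|\le C\psi(x)$ by \eqref{e-S} and \eqref{e-cor}. Hence
\[
\cN u(x)\ge\Bigl(\frac\Lambda K-1\Bigr)^{p-1}-CM\quad\text{and}\quad E_\tau(x)\le\Bigl(CM-c\Bigl(\frac\Lambda K\Bigr)^{p-1}\Bigr)\psi(x).
\]
We fix $\Lambda$ so large that $\cN u(x)\ge1$ and $E_\tau(x)\le0$.

\emph{The vertices $y_s$, $0<s<S$.} Here $\cN u(y_s)=0$, because $u$ is affine along the path and $u(y_s)=u(x_s)$. The number $E_\tau(y_s)$ is a positive multiple of
\begin{multline*}
\frac M\tau\Bigl(\Phi\bigl(1+\tau(f(s+1)-f(s))\bigr)-\Phi\bigl(1+\tau(f(s)-f(s-1))\bigr)\Bigr)\\
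+|\tau|^{p-2}\Phi\bigl((1+s)(\psi(x_s)-\psi(y_s))\bigr)
\le-\frac{c\psi_0}S+|\tau|^{p-2}\bigl(S\psi(x_s)\bigr)^{p-1}.
\end{multline*}
By \eqref{e-S} and the choice of $m$,
\[
S^p\psi(x_s)^{p-1}\le C(1+r)^{2p-(m-1)(p-1)}\le C(1+r)^{-m}=C\psi_0 .
\]
As $p>2$, we get $E_\tau(y_s)\le0$ for small $|\tau|$, uniformly in $r$, $k$ and $s$. Thus Lemma~\ref{l-red} applies.
\end{proof}

\end{document}
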